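\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{proposition-def}[theorem]{Proposition-Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\NN{\mathbb{N}}
\def\Ft{\mathbb{F}_2}
\def\FF{\mathbf{F}}
\def\RR{\mathcal{R}}
\def\ZZ{\mathcal{Z}}
\def\UU{\mathcal{U}}
\def\DD{\mathcal{D}}
\def\AAA{\mathfrak{A}}
\def\Aut{\mathrm{Aut}}
\def\Ad{\mathrm{Ad}}
\def\EL{\mathrm{EL}}
\def\GL{\mathrm{GL}}
\def\dist{\mathrm{dist}}
\def\op{\mathrm{op}}
\def\eps{\varepsilon}
\def\ot{\mathbin{\overline{\otimes}}}
\def\cat{{}^{\frown}}
\def\acts{\curvearrowright}

\begin{document}

\title{No Borel Criterion for the Existence or the Uniqueness of Cartan Subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
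\maketitle

\begin{abstract}
We prove that having a Cartan subalgebra, and being a group measure space factor, are complete analytic properties of a separable II$_1$ factor. No Borel condition even separates the group measure space factors from the factors without Cartan subalgebra. In particular, there is no intrinsic local criterion for the existence of a Cartan subalgebra.
We also prove that no Borel condition decides whether the factor of an ergodic equivalence relation has a unique Cartan subalgebra, even among relations with relative property (T).
\end{abstract}

\section{Introduction}

Cartan subalgebras are the link between II$_1$ factors and orbit equivalence. By Feldman and Moore \cite{FM77}, a Cartan inclusion $A\subset M$ amounts to an ergodic probability measure preserving (p.m.p.) countable equivalence relation together with a $2$-cocycle. The basic example is the group measure space construction $L^\infty(X)\subset L^\infty(X)\rtimes\Lambda$ of Murray and von Neumann \cite{MvN36}. Two questions thus come first when a factor is studied by ergodic theory: does it have a Cartan subalgebra, and is this subalgebra unique?

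Many obstructions to \textbf{existence} are known, starting with Voiculescu's theorem on free group factors \cite{Voi96}, followed by \cite{OP10a}, \cite{PV14}, \cite{Ioa15}. One would like a necessary and sufficient condition, stated in terms of approximations of finite subsets of $M$, as for hyperfiniteness. S.~Popa found a local criterion of this kind for the existence of an s-MASA \cite{Pop19}, a property shared by all factors with a Cartan subalgebra. A.~S.~Krogager and S.~Vaes showed that this property is strictly weaker, and recorded the remaining question \cite{KV19}:
\emph{``It is a wide open problem to give an intrinsic criterion for a II$_1$ factor $M$ to admit a Cartan subalgebra $A$.''}

We show that there is no local criterion, and more generally no Borel one (Th.~\ref{th:existence} and Cor.~\ref{cor:analytic}). The same holds for the problem of recognizing group measure space factors.

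\bigskip

\textbf{Uniqueness} is what turns invariants of equivalence relations into invariants of factors. Popa's relative property (T) was introduced with this aim \cite{Pop06a}, and D.~Gaboriau produced relative property (T) actions of all non-amenable free products, with prescribed restrictions to the free factors \cite{Gab11}. Uniqueness holds for all free ergodic actions of non-abelian free groups \cite{PV14}, and it fails in general \cite{CJ82}, \cite{OP10b}.

The closest earlier results concern factors with several Cartan subalgebras. A.~Speelman and S.~Vaes \cite{SV12} and P.~Spaas \cite{Spa18} showed that the conjugacy relations between the Cartan subalgebras of a single factor can be very complicated. Krogager and Vaes \cite{KV17} determined all the \emph{group measure space} Cartan subalgebras of certain factors. These results do not address the complexity of existence or of uniqueness, for which one has to control \emph{all} Cartan subalgebras throughout a large family of factors. We prove that uniqueness admits no Borel criterion either, even under relative property (T) (Th.~\ref{th:uniqueness}).

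\begin{center}
$*\quad*\quad*$
\end{center}

We now fix the terminology. All von Neumann algebras below have separable predual.

\begin{definition}
A \textbf{Cartan subalgebra} of a tracial von Neumann algebra $M$ is a maximal abelian subalgebra whose normalizer generates $M$. A II$_1$ factor is a \textbf{group measure space factor} if it is isomorphic to $L^\infty(X)\rtimes\Lambda$ for a free ergodic p.m.p. action of a countable group $\Lambda$.
\end{definition}

\begin{definition}\cite[Def.~4.1, 5.10.1]{Pop06a}\label{def:rigid}
An inclusion $A\subset M$ is \textbf{rigid} if for each $\eta>0$ there are a finite set $\mathcal J\subset M$ and $\delta>0$ with the following property. Let $\xi$ be a unit vector in an $M$-$M$-bimodule, whose left and right vector states are $\delta$-close to the trace, and such that $\Vert x\xi-\xi x\Vert<\delta$ for $x\in\mathcal J$. Then $\xi$ is $\eta$-close to an $A$-central vector.
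A p.m.p. equivalence relation, or a free action, has \textbf{relative property (T)} if its Cartan inclusion is rigid.
\end{definition}

A tracial von Neumann algebra with a generating sequence of unitaries is the same thing as a tracial state on $C^*(\FF_\infty)$. These states form a compact metrizable space, in which those giving II$_1$ factors form a Borel set. An isomorphism invariant class of factors is called \textbf{Borel}, \textbf{analytic} or \textbf{coanalytic} if the corresponding set of states is. A local criterion is built from inequalities between traces of polynomials, with quantifiers over positive numbers and over finite subsets of the unit ball. Such quantifiers can be restricted to countable dense sets, so a local criterion defines a Borel class.

A \textbf{tree} is a non-empty set $T$ of finite sequences of natural numbers which is closed under taking initial segments. It is \textbf{ill-founded} if it has an infinite branch, and \textbf{well-founded} otherwise. In the compact space of trees, the ill-founded ones form a complete analytic set, which is therefore not coanalytic \cite[27.1]{Kec95}. A family of algebras $(M_T)$ indexed by trees is \textbf{continuous} if it is given by a continuous map to the above space of states.

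\begin{theorem}\label{th:existence}
There is a continuous family $(M_T)$ of II$_1$ factors such that
\begin{enumerate}
\item if $T$ is ill-founded, then $M_T$ is a group measure space factor;
\item if $T$ is well-founded, then $M_T$ has no Cartan subalgebra.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:analytic}
The class of II$_1$ factors with a Cartan subalgebra and the class of group measure space factors are complete analytic. No coanalytic class, and in particular no Borel class, lies between the two.
\end{corollary}

The construction also applies to group von Neumann algebras.

\begin{corollary}\label{cor:groups}
In the space of quotients of $\FF_\infty$, the set of groups $G$ such that $L(G)$ has a Cartan subalgebra is complete analytic.
\end{corollary}

We write $L(\RR)$ for the untwisted von Neumann algebra of an equivalence relation $\RR$.

\begin{theorem}\label{th:uniqueness}
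There are ergodic p.m.p. equivalence relations $\RR_T$ with relative property (T), on a fixed space $(X,\mu)$, such that the family $(L(\RR_T))$ is continuous and
\begin{enumerate}
\item if $T$ is well-founded, then $L^\infty(X)$ is the only Cartan subalgebra of $L(\RR_T)$ up to unitary conjugacy;
\item if $T$ is ill-founded, then $L(\RR_T)$ has continuum many unitary conjugacy classes of Cartan subalgebras, and only countably many of them contain an image of $L^\infty(X)$ under an automorphism.
\end{enumerate}
Consequently, uniqueness of the Cartan subalgebra is not an analytic property, whether it is understood up to unitary conjugacy or up to automorphism.
\end{theorem}

All these factors are crossed products $(N\ot L^\infty(Y))\rtimes\FF_\infty$, with $N$ hyperfinite. Their Cartan subalgebras are completely described in Theorem~\ref{th:classification}: they correspond to the $0$--$1$ sequences that solve, up to finitely many errors, one system of constraints for each free generator. Countably many such systems suffice to encode a tree.

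The proof uses the dichotomy of Popa and Vaes \cite{PV14}. The reduction to measurable fields of Cartan subalgebras follows the approach of \cite{Spa18}, where the action on $N$ is trivial. Pairs of Cartan subalgebras in Fourier duality appear in \cite{OP10b} and \cite{SV12}. The passage from a dense property (T) subgroup to a compact group is in the spirit of \cite{Ioa11}, and the vectors to which we apply the spectral gap are modelled on the weak compactness vectors of \cite{OP10a}.

The groups in the proof of Corollary~\ref{cor:groups} have a central element of order two. We do not know whether the corollary holds among ICC groups, nor whether Corollary~\ref{cor:analytic} holds among property (T) factors.

\section{Proofs}

\textbf{Notation}

\begin{itemize}
\item $\UU(M)$ is the unitary group of $M$, $E_B$ is the trace preserving conditional expectation onto $B$, and $\dist(x,B)=\Vert x-E_B(x)\Vert_2$.
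\item $B\sim B'$ means that $B$ and $B'$ are unitarily conjugate in the ambient algebra.
\item $\eps=^*\eps'$ means that the sequences $\eps,\eps'$ differ in finitely many places.
\item $\Ft$ is the field with two elements, and $\FF_n$ is the free group of rank $n$.
\item $\EL_3(\AAA)$ is the group generated by the elementary $3\times3$ matrices over a ring $\AAA$.
\item A p.m.p. action $\Lambda\acts\Omega$ has \textbf{spectral gap} if there are a finite set $F\subset\Lambda$ and $\kappa>0$ such that
\begin{equation}\label{eq:gap}
\Big\Vert \xi-\int\xi\Big\Vert^2\leq\kappa\sum_{g\in F}\Vert\xi\circ g-\xi\Vert^2\qquad\text{for all }\xi\in L^2(\Omega).
\end{equation}
The inequality then extends to Hilbert space valued $\xi$. Ergodic actions of property (T) groups and Bernoulli shifts of non-amenable groups have spectral gap.
\end{itemize}

We use the following known results.
\begin{itemize}
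\item[(F1)] \cite[Th.~2.1, Cor.~2.3]{Pop06b} For $P,Q\subset M$, write $P\prec Q$ if $L^2(M)$ has a non-zero $P$-$Q$-subbimodule that is finitely generated over $Q$. Equivalently, there are projections $p\in P$, $q\in Q$, a normal unital homomorphism $\varphi:pPp\to qQq$ and a non-zero partial isometry $v\in qMp$ with $\varphi(x)v=vx$. This holds if $\Vert E_Q(u)\Vert_2$ is bounded below on a group of unitaries generating $P$. It implies $Q'\cap M\prec P'\cap M$ \cite[Lem.~3.5]{Vae08}.
\item[(F2)] \cite[Th.~A.1]{Pop06a} If $A,B$ are Cartan subalgebras of a II$_1$ factor and $A\prec B$, then $A\sim B$.
\item[(F3)] \cite[Th.~1.6]{PV14} For a trace preserving action of $\FF_\infty$ on an amenable algebra $P$, every Cartan subalgebra $A$ of $P\rtimes\FF_\infty$ satisfies $A\prec P$.
\item[(F4)] \cite{CFW81} Any two Cartan subalgebras of the hyperfinite II$_1$ factor are conjugate by an automorphism.
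\item[(F5)] \cite{Kad84} In a finite von Neumann algebra, every projection is equivalent to a projection of any given maximal abelian subalgebra.
\item[(F6)] For a finitely generated unital ring $\AAA$, the group $\EL_3(\AAA)$ has property (T) \cite{EJ10}, and the pair $(\AAA^3\rtimes\EL_3(\AAA),\AAA^3)$ has relative property (T) \cite{Kas07}.
\end{itemize}

\medskip
\noindent\textbf{The model.} For $j\geq1$, put $m_j=j+10$, $E_j=(\Ft^{m_j})^3$ and $D_j=\vert E_j\vert$. These sizes are chosen so that
\begin{equation}\label{eq:sizes}
\sum_j\frac1{D_j-1}<10^{-9}.
\end{equation}
The $j$-th \textbf{block} is the matrix algebra $N_j=B(\ell^2(E_j))$. Let $N=\overline{\bigotimes}_jN_j$ be the hyperfinite II$_1$ factor, with trace $\tau$. We write $N_{\leq a}$, $N_{(a,b]}$ and $N_{>a}$ for the partial tensor products.

For $e,f\in E_j$ and $h\in H_j:=\GL(E_j)$, define unitaries of $N_j$ by
\[
X_e\delta_x=\delta_{x+e},\qquad Z_f\delta_x=(-1)^{f\cdot x}\delta_x,\qquad U_h\delta_x=\delta_{hx}.
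\]
Then $Z_fX_e=(-1)^{f\cdot e}X_eZ_f$, and $\Ad U_h$ sends $X_e$ to $X_{he}$ and $Z_f$ to $Z_{h^{-\mathrm t}f}$. The Fourier transform of $E_j$ exchanges $X_e$ with $Z_e$, and $U_h$ with $U_{h^{-\mathrm t}}$.

Put $W_j^0=\{Z_f:f\in E_j\}$ and $W_j^1=\{X_e:e\in E_j\}$. For a sequence $\eps=(\eps_j)$ of $0$'s and $1$'s, let
\[
W_\eps=\bigoplus_jW_j^{\eps_j}\qquad\text{and}\qquad C_\eps=W_\eps''.
\]
Each $C_\eps$ is a Cartan subalgebra of $N$. If $\eps=^*\eps'$, then $C_\eps\sim C_{\eps'}$, by finitely many Fourier transforms.

The compact group $K=\prod_jH_j$ acts on $N$ by $\bigotimes_j\Ad U_{h_j}$, and it preserves every $W_\eps$. Let $\AAA_0\subset\prod_jM_{m_j}(\Ft)$ be the unital subring generated by two elements: the sequence of matrix units $e_{11}$, and the sequence of cyclic permutation matrices. It surjects onto each $M_{m_j}(\Ft)$. These simple rings are pairwise non-isomorphic, so $\AAA_0$ surjects onto their finite products. Since $\EL_3(M_{m_j}(\Ft))=H_j$, we conclude that
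\[
G_0:=\EL_3(\AAA_0)
\]
is a dense subgroup of $K$. By (F6), its translation action on $K$ has spectral gap.

\medskip
Each block is a tensor product of $3m_j$ copies of $M_2(\mathbb C)$, one for each coordinate of $E_j$. We call them \textbf{qubits}. Given $\eps$, the qubits of $N_j$ have \textbf{orientation} $\eps_j$. We use three kinds of unitaries, called \textbf{gates}:
\begin{itemize}
\item the \textbf{swap} of two qubits;
\item the \textbf{twisted swap}, which is the swap followed by the Fourier transform on both qubits;
\item the \textbf{Toffoli gate}, which is the permutation $(x_1,x_2,x_3)\mapsto(x_1,x_2,x_3+x_1x_2)$ on three qubits of one block.
\end{itemize}
A \textbf{layer} is an automorphism $\bigotimes_n\Ad g_n$ of $N$, where the $g_n$ are gates on pairwise disjoint sets of qubits.

\begin{lemma}[Layers as constraints]\label{lem:layers}\
\begin{itemize}
\item[(a)] Let $\theta\in\Aut(N)$ satisfy $\theta(C_\eps)\sim C_\eps$. If $(c_n)$ is a sequence of unitaries of $C_\eps$ which is central in $N$, then $\dist(\theta(c_n),C_\eps)\to0$.
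\item[(b)] A layer $\theta$ satisfies $\theta(C_\eps)\sim C_\eps$ if and only if all but finitely many of its gates normalize $C_\eps$.
\item[(c)] A swap normalizes $C_\eps$ if and only if its two qubits have the same orientation. A twisted swap does so if and only if they have opposite orientations. A Toffoli gate does so if and only if its qubits have orientation $0$.
\end{itemize}
\end{lemma}

{\em Proof.} (a) If $u\theta(C_\eps)u^*=C_\eps$, then $u\theta(c_n)u^*\in C_\eps$. Since $(\theta(c_n))$ is central, $\Vert u\theta(c_n)u^*-\theta(c_n)\Vert_2\to0$.

(b) Finitely many gates form an inner automorphism, which proves sufficiency. If a gate $g_n$ does not normalize $C_\eps$, it moves some unitary $c_n\in C_\eps$, supported on its qubits, out of $C_\eps$. There are finitely many combinations of a kind of gate with orientations, so we may take $\dist(\theta(c_n),C_\eps)$ bounded below. If this occurs infinitely often, (a) is violated.

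(c) This is clear for the two swaps. A permutation of $\Ft^3$ normalizes the diagonal algebra. It normalizes the span of the translations only if it is affine, because translations are the only permutation matrices in that span. The Toffoli gate is not affine.
\hfill$\square$

\subsection{Proof of Theorem~\ref{th:existence}}\label{sec:existence}

The proof rests on the following classification, which is established in Section~\ref{sec:classification}.

\begin{theorem}\label{th:classification}
Let $\Gamma=\FF_\infty$, and let $\sigma:\Gamma\to\Aut(N)$ be a homomorphism whose image contains $G_0$. Let $\Gamma\acts(Y,\nu)$ be a free p.m.p. action whose restriction to $\ker\sigma$ has spectral gap. Put $\ZZ=L^\infty(Y)$, and consider the II$_1$ factor
\[
M=(N\ot\ZZ)\rtimes\Gamma
\]
of the diagonal action. Call $\eps$ a \textbf{solution} if $\sigma_g(C_\eps)\sim C_\eps$ in $N$ for all $g\in\Gamma$.

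Then $\eps\mapsto C_\eps\ot\ZZ$ induces a bijection from the set of solutions modulo $=^*$ onto the set of unitary conjugacy classes of Cartan subalgebras of $M$.
\end{theorem}

Let $S$ be the set of all finite sequences of natural numbers, and let $s\cat m$ be the sequence $s$ followed by $m$. For a tree $T$, let
\[
T^\uparrow=\{s\in S:\ t\leq s\text{ coordinatewise, for some }t\in T\text{ of the same length as }s\}.
\]
This is a tree containing $T$. By K\"onig's lemma, it is ill-founded if and only if $T$ is. Whether a given $s$ belongs to $T^\uparrow$ depends on finitely many questions ``$t\in T$?''.

Relabel the blocks by $S\times\NN$ through a fixed bijection, and call $\{s\}\times\NN$ the \textbf{row} of $s$. A gate between two blocks will always act on their first qubits. Define the following layers.
\begin{itemize}
\item For $i=0,1$, the layer $\rho_i$ consists of the swaps between $(s,n)$ and $(s,n+1)$, for all $s\in S$ and all $n\equiv i$ mod $2$.
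\item For $s\in S$, the layer $\theta_s$ consists of the swaps between $(s,m)$ and $(s\cat m,0)$, for all $m\in\NN$.
\item For $s\notin T^\uparrow$, the layer $\psi_s^T$ consists of the twisted swaps between $(\emptyset,n)$ and $(s,n)$, for all $n\in\NN$. For $s\in T^\uparrow$, put $\psi_s^T=\mathrm{id}$.
\end{itemize}
Write $\Gamma=\Gamma_1*\Gamma_2$, with $\Gamma_1=\FF_2$ and $\Gamma_2=\FF_\infty$. Let $\sigma^T$ be trivial on $\Gamma_1$. Let it send the free generators of $\Gamma_2$, in a fixed order, to a finite generating set of $G_0$ and to the $\rho_i$, $\theta_s$ and $\psi_s^T$. Take for $Y$ the Bernoulli shift $\{0,1\}^\Gamma$ with its uniform measure; $\Gamma_1$ acts on it with spectral gap. Let $M_T$ be the factor of Theorem~\ref{th:classification}.

For each $g\in\Gamma$, the automorphism $\sigma^T_g$ is a locally constant function of $T$. Generate $M_T$ by a fixed sequence of unitaries of $N\ot\ZZ$ and the canonical unitaries $u_g$. The trace of every word in these generators is locally constant in $T$, so the family is continuous.

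\medskip
By Lemma~\ref{lem:layers}, the class of $C_\eps$ is fixed by $\rho_0$ and $\rho_1$ if and only if $\eps(s,n)=\eps(s,n+1)$ for all but finitely many pairs $(s,n)$. This means that $\eps$ is $=^*$ to a sequence that is constant on each row. We identify such a sequence with a function $\eps:S\to\{0,1\}$. By the same lemma, this function is a solution if and only if
\begin{align}
&\text{for each }s,\quad \eps(s\cat m)=\eps(s)\ \text{ for all but finitely many }m,\label{eq:children}\\
&\text{for each }s\notin T^\uparrow,\quad \eps(s)\neq\eps(\emptyset).\label{eq:forbidden}
\end{align}

Suppose that $M_T$ has a Cartan subalgebra, so that there is a solution $\eps$. By (\ref{eq:children}), there is an infinite sequence of natural numbers all of whose initial segments $s$ satisfy $\eps(s)=\eps(\emptyset)$. By (\ref{eq:forbidden}), it is a branch of $T^\uparrow$. Hence $T$ is ill-founded, which proves assertion 2.

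Conversely, let $\alpha$ be a branch of $T^\uparrow$. Define
\begin{equation}\label{eq:alpha}
\eps_\alpha(s)=1\quad\Longleftrightarrow\quad s_i\geq\alpha_i\ \text{ for all }i<\mathrm{length}(s).
\end{equation}
Then $\eps=\eps_\alpha$ satisfies (\ref{eq:children}). Moreover $\eps(\emptyset)=1$, and $\eps(s)=1$ implies $s\in T^\uparrow$. So (\ref{eq:forbidden}) holds, and $A=C_\eps\ot\ZZ$ is a Cartan subalgebra of $M_T$.

Remove from each layer the finitely many gates that do not normalize $C_\eps$. This amounts to multiplying the unitary $u_g$ of each free generator by a unitary of $N$. As $\Gamma$ is free, we obtain a new representation $g\mapsto u'_g\in\UU(N)u_g$ of $\Gamma$. The remaining gates, and the elements of $G_0$, normalize both groups $W_\eps$ and $W_{1-\eps}$. Therefore the unitaries $wu'_g$, with $w\in W_{1-\eps}$ and $g\in\Gamma$, form a group $\Lambda\simeq W_{1-\eps}\rtimes\Gamma$. This group normalizes $A$ and generates $M_T$ together with $A$. Its non-trivial elements have zero expectation onto $A$. Thus $M_T=A\rtimes\Lambda$. The action is free because $A$ is maximal abelian, and ergodic because $M_T$ is a factor. This proves assertion 1.
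\hfill$\square$

\paragraph{Proof of Corollary~\ref{cor:analytic}}
By Theorem~\ref{th:existence}, any class between the two pulls back to the set of ill-founded trees. It remains to see that both classes are analytic.

Code the unitaries of the algebra of a tracial state by $\Vert\cdot\Vert_2$-Cauchy sequences of contractions in a fixed countable dense $*$-subalgebra of $C^*(\FF_\infty)$. The algebra has a Cartan subalgebra if and only if there are sequences of unitaries $(a_n)$ and $(v_n)$, each enumerating a group, such that:
\begin{itemize}
\item the $a_n$ commute, and each $v_na_mv_n^*$ lies in their closed linear span;
\item the $v_na_m$ span a dense subspace;
\item for each $x$ in the countable dense subalgebra, the convex hull of the $a_nxa_n^*$ is at distance zero from the span of the $a_n$.
\end{itemize}
Here closures and distances refer to $\Vert\cdot\Vert_2$. These conditions are Borel in the state and the codes. For group measure space factors, add the condition that $\tau(v_na_m)=0$ whenever $v_n\neq1$.
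\hfill$\square$

\paragraph{Proof of Corollary~\ref{cor:groups}}
The set is analytic by the preceding argument. Let $\mathcal P\subset\UU(N)$ be the countable group generated by all the $X_e$ and $Z_f$. It is preserved by $\sigma^T$. The group
\[
G_T=\Big(\mathcal P\times\bigoplus_\Gamma\mathbb Z/2\mathbb Z\Big)\rtimes\Gamma
\]
depends continuously on $T$. The central element $-1$ splits $L(\mathcal P)$ as $L(\mathcal P/{\pm1})\oplus N$, and $\mathcal P/{\pm1}$ is abelian. Hence
\[
L(G_T)=\big((L(\mathcal P/{\pm1})\ot\ZZ)\rtimes\Gamma\big)\oplus M_T.
\]
The first summand comes from a free action, so it has a Cartan subalgebra. Thus $L(G_T)$ has one if and only if $M_T$ does.
\hfill$\square$

\subsection{Proof of Theorem~\ref{th:uniqueness}}

We keep $\Gamma_1$, $G_0$, $\rho_i$ and $\theta_s$, and we make three changes.

\emph{The base.} By \cite[Th.~1.3]{Gab11}, $\Gamma=\Gamma_1*\Gamma_2$ has a free ergodic action on a space $Y$, with relative property (T), whose restriction to $\Gamma_1$ is a Bernoulli shift. We use this action.

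\emph{The layers $\psi^T_s$.} For $s\notin T^\uparrow$, the layer $\psi_s^T$ now consists of one Toffoli gate in each block of the row of $s$.

\emph{Additional generators.} Let $\DD=\bigoplus_j\Ft^{m_j}$, so that $E:=\bigoplus_jE_j=\DD^3$. Let $\xi_{s,n}\in\DD$ be the first basis vector of the summand labelled $(s,n)$. Fix a bijection $\iota:S\to\NN$. Define operators $r_1,r_2$ on $\DD$ by
\[
r_1\xi_{s,n}=\xi_{s,n+1},\qquad r_2\xi_{\emptyset,\iota(s)}=\xi_{s,0},
\]
and by $0$ on the other basis vectors. Let $\AAA$ be the ring of operators generated by $\AAA_0$, $r_1$ and $r_2$. It is finitely generated, and $\DD=\AAA\,\xi_{\emptyset,0}$.

The matrices of the elements of $\AAA$ have finitely many non-zero entries in each row and each column. So $g\in\EL_3(\AAA)$ acts on $N$ by
\[
Z_f\mapsto Z_{gf},\qquad X_e\mapsto X_{g^{-\mathrm t}e}\qquad(e,f\in E).
\]
We let finitely many further free generators of $\Gamma_2$ act as a generating set of $\EL_3(\AAA)$. Denote by $\Gamma_3$ the subgroup that they generate.

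\medskip
Let $M$ be the resulting factor. It depends continuously on $T$, as before. Let $C_0$ be the Cartan subalgebra of the zero sequence, and put $A=C_0\ot\ZZ$.

We have $C_0=L^\infty(\prod_jE_j)$, and $N$ is the algebra of the equivalence relation of translation by $E$ on $\prod_jE_j$. Each generator of $\Gamma$ now acts on $N$ through a measure preserving transformation of $\prod_jE_j$ that normalizes this relation. Since $\Gamma$ acts freely on $Y$, we get
\[
(A\subset M)=(L^\infty(X)\subset L(\RR_T)),
\]
where $X=\prod_jE_j\times Y$ and $\RR_T$ is generated by $E$ and by the diagonal action of $\Gamma$.

\medskip
Step 1. \emph{$\RR_T$ has relative property (T).} The module $E=\DD^3$ is a quotient of $\AAA^3$. By (F6), the pair $(E\rtimes\EL_3(\AAA),E)$ has relative property (T). For a semidirect product with an abelian group, this property is unchanged when the acting group is replaced by one that surjects onto it \cite[Cor.~2]{CT11}. So $(E\rtimes\Gamma_3,E)$ has it as well. By \cite[Prop.~5.1]{Pop06a}, the inclusion $C_0=L(E)\subset L(E\rtimes\Gamma_3)$ is rigid. The inclusion $\ZZ\subset\ZZ\rtimes\Gamma$ is rigid by the choice of $Y$.

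Hence $C_0$ and $\ZZ$ are both rigid in $M$. In any $M$-$M$-bimodule, the projections onto the $C_0$-central and onto the $\ZZ$-central vectors commute. Therefore $A\subset M$ is rigid.

\medskip
Step 2. \emph{The well-founded case.} Let $\eps$ be a solution. As before, we may assume that it is constant on rows, and it satisfies (\ref{eq:children}). The Toffoli layers force $\eps(s)=0$ for $s\notin T^\uparrow$. So if $\eps(\emptyset)=1$, then $T^\uparrow$ has a branch, which is excluded. Thus $\eps(\emptyset)=0$.

Consider the elementary matrix $g=e_{12}(r_2)$ and the vectors $f_s=(0,\xi_{\emptyset,\iota(s)},0)$. The $Z_{f_s}$ form a central sequence in $C_\eps$, and $gf_s=f_s+(\xi_{s,0},0,0)$. If $\eps(s)=1$, then $Z_{gf_s}$ is orthogonal to $C_\eps$. By Lemma~\ref{lem:layers}(a), the set $\{s:\eps(s)=1\}$ is finite. By (\ref{eq:children}), it is empty. Theorem~\ref{th:classification} now gives assertion 1.

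\medskip
Step 3. \emph{The ill-founded case.} Let $\alpha$ be a branch of $T^\uparrow$, and define $\eps=\eps_\alpha$ by (\ref{eq:alpha}). All the layers fix the class of $C_\eps$. The sum of the summands of $\DD$ with orientation $0$ is $\AAA$-invariant, since it is a union of rows that omits the row of $\emptyset$. So $\EL_3(\AAA)$ preserves $\{f:Z_f\in W_\eps\}$, and its contragredient preserves the annihilator $\{e:X_e\in W_\eps\}$. Thus $\eps_\alpha$ is a solution.

Every sequence that dominates $\alpha$ is again a branch of $T^\uparrow$, and distinct branches give solutions that differ on a whole row. Hence there are continuum many classes of Cartan subalgebras.

We finish with Popa's separability argument, as used in \cite{Gab11}. Let $(\Theta_i)$ be an uncountable family of automorphisms of $M$. Take $\mathcal J$ and $\delta$ as in Definition~\ref{def:rigid}, for $\eta=1/2$. There are $i\neq i'$ with $\Vert\Theta_i(x)-\Theta_{i'}(x)\Vert_2<\delta$ for all $x\in\mathcal J$. Let $M$ act on $L^2(M)$ through $\Theta_i$ on the left and through $\Theta_{i'}$ on the right. Rigidity, applied to the vector $1$, gives $\xi\neq0$ with $\Theta_i(a)\xi=\xi\Theta_{i'}(a)$ for all $a\in A$. By (F2), $\Theta_i(A)\sim\Theta_{i'}(A)$. So the images of $A$ under automorphisms fall into countably many classes.

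Finally, either form of uniqueness pulls back to the set of well-founded trees, which is not analytic.
\hfill$\square$

\subsection{Proof of Theorem~\ref{th:classification}}\label{sec:classification}

We start by comparing subalgebras of $N$ at infinity. For a von Neumann subalgebra $B\subset N$, the formula
\[
\omega_B(x\otimes y^\op)=\tau(E_B(x)y)
\]
defines a state on the algebraic tensor product $N\otimes N^\op$. It is the vector state of the Jones projection $e_B$ in the $N$-$N$-bimodule $L^2\langle N,e_B\rangle$.

\begin{proposition-def}[Distance at infinity]\label{prop:infinity}
For $B,B'\subset N$ and $a\in\NN$, put
\[
d_a(B,B')=\sup_{b>a}\big\Vert(\omega_B-\omega_{B'})\vert_{N_{(a,b]}\otimes N_{(a,b]}^\op}\big\Vert.
\]
These pseudometrics are bounded by $2$, decrease with $a$, and are $K$-invariant. Write $B\approx B'$ if $d_a(B,B')\to0$. Then
\begin{itemize}
\item[(a)] $\vert\tau((E_B(x)-E_{B'}(x))y)\vert\leq d_a(B,B')$ for all contractions $x,y\in N_{>a}$;
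\item[(b)] $B\sim B'$ implies $B\approx B'$;
\item[(c)] $C_\eps\approx C_{\eps'}$ implies $\eps=^*\eps'$.
\end{itemize}
\end{proposition-def}

{\em Proof.} The group $K$ preserves each $N_{(a,b]}$, which gives the invariance. For (a), approximate $x$ and $y$ by their expectations onto $N_{(a,b]}$.

For (b), note that $\omega_{uBu^*}$ is the vector state of $ue_Bu^*$. If $u_0\in\UU(N_{\leq a})$, then $d_a(u_0Bu_0^*,B)=0$. Hence
\[
d_a(uBu^*,B)\leq2\Vert ue_Bu^*-u_0e_Bu_0^*\Vert\leq4\Vert u-u_0\Vert_2,
\]
and the right-hand side can be made small when $a$ is large.

For (c), suppose that $\eps_j\neq\eps'_j$ for some $j>a$. Apply (a) to $x=y\in W_j^{\eps_j}\setminus\{1\}$, to get $d_a(C_\eps,C_{\eps'})\geq1$.
\hfill$\square$

\medskip
A family $(B_s)$ of subalgebras of $N$ is \textbf{measurable} if $s\mapsto\tau(E_{B_s}(x)y)$ is measurable for all $x,y\in N$.

\begin{lemma}\label{lem:gap}
Let $\Lambda\acts\Omega$ have spectral gap. Let $(B_s)_{s\in\Omega}$ be a measurable family such that $B_{gs}\approx B_s$ for all $g\in\Lambda$ and almost all $s$. Then $B_s\approx B_{s'}$ for almost all $(s,s')$.
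\end{lemma}

{\em Proof.} Fix $a<b$, and let $\varrho_s$ be the density matrix of $\omega_{B_s}$ on the matrix algebra $N_{(a,b]}\otimes N_{(a,b]}^\op$. The Powers--St\o rmer inequalities \cite{PS70} read
\[
\Vert\varrho^{1/2}-\varrho'^{1/2}\Vert_{\mathrm{HS}}^2\leq\Vert\varrho-\varrho'\Vert_1\leq2\Vert\varrho^{1/2}-\varrho'^{1/2}\Vert_{\mathrm{HS}}.
\]
Applying (\ref{eq:gap}) to $\xi(s)=\varrho_s^{1/2}$, we get
\[
\iint\Vert\varrho_s-\varrho_{s'}\Vert_1^2\,ds\,ds'\leq8\Big\Vert\xi-\int\xi\Big\Vert^2\leq8\kappa\sum_{g\in F}\int d_a(B_{gs},B_s)\,ds.
\]
As $b\to\infty$, the left-hand side increases to $\iint d_a(B_s,B_{s'})^2$. As $a\to\infty$, the right-hand side tends to $0$ by dominated convergence. Since $d_a$ decreases with $a$, the lemma follows.
\hfill$\square$

\medskip
The next proposition is the heart of the proof.

\begin{proposition}\label{prop:invariant}
Let $B\subset N$ be a Cartan subalgebra such that $k(B)\approx B$ for all $k\in K$. Then $B\sim C_\eps$ for some $\eps$.
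\end{proposition}

{\em Proof.} By (F4), there is a decomposition $N=\overline{\bigotimes}_lQ_l$, with $Q_l\simeq M_2(\mathbb C)$, in which $B$ is the product of the diagonal subalgebras. The expectation onto $N_{>a}$ is the average over conjugation by $\UU(N_{\leq a})$, and likewise for $Q_{>l}$. It follows that, for fixed $a$, the unit ball of $Q_{>l}$ is uniformly $\Vert\cdot\Vert_2$-close to $N_{>a}$ when $l$ is large. The same holds with the two decompositions exchanged. Since $E_B(Q_{>l})\subset Q_{>l}$, we obtain for every $a$
\begin{equation}\label{eq:tails}
\lim_{b\to\infty}\ \sup\{\dist(E_B(x),N_{>a}):\ x\in N_{>b},\ \Vert x\Vert\leq1\}=0.
\end{equation}

Step 1. \emph{Averaging over $K$.} The map
\[
\Phi=\int_KE_{k(B)}\,dk=\int_Kk\circ E_B\circ k^{-1}\,dk
\]
is unital, completely positive and trace preserving, and it commutes with $K$. By dominated convergence, $\gamma_a:=\int_Kd_a(k(B),B)\,dk$ tends to $0$.

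Let $b>a$, and let $x\in N_{>b}$ be a contraction. The element $y=E_{N_{>a}}(\Phi(x)-E_B(x))$ has norm at most $2$. By Proposition-Definition~\ref{prop:infinity}(a),
\[
\Vert y\Vert_2^2=\tau\big((\Phi(x)-E_B(x))y^*\big)\leq2\gamma_a.
\]
By (\ref{eq:tails}), both $E_B(x)$ and $\Phi(x)$ are uniformly close to $N_{>a}$ when $b$ is large. We can therefore fix $b$ such that
\begin{equation}\label{eq:close}
\Vert\Phi(x)-E_B(x)\Vert_2\leq3\cdot10^{-4}\qquad\text{for all contractions }x\in N_{>b}.
\end{equation}
Put $\eta=10^{-3}$. Since $\Phi$ commutes with $K$, we deduce
\begin{equation}\label{eq:equivariant}
\dist(k(x),B)\leq\dist(x,B)+\eta\qquad\text{for all }k\in K\text{ and all contractions }x\in N_{>b}.
\end{equation}

Step 2. \emph{A zero-one law.} Call $w\in N$ \textbf{pure} if $w=\prod_{j\in F}w_j$, with $F$ finite and $w_j\in(W_j^0\cup W_j^1)\setminus\{1\}$. Put
\[
\lambda(w)=\tau(\Phi(w)w^*)=\int_K\Vert E_{k(B)}(w)\Vert_2^2\,dk\in[0,1].
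\]
We claim that
\begin{equation}\label{eq:eigen}
\Vert\Phi(w)-\lambda(w)w\Vert_2\leq2\cdot10^{-4}.
\end{equation}

Put $w_j=1$ for $j\notin F$. For every $j$, let $L_j\subset H_j$ be the stabilizer of $w_j$, and let $p_j\in N_j$ be the projection onto the $L_j$-invariant vectors of $\ell^2(E_j)$. Then $p_j$ has rank at most $3$, and
\begin{equation}\label{eq:commutant}
\{U_h:h\in L_j\}'\cap N_j=p_jN_jp_j\oplus(1-p_j)\,\mathrm{span}\{1,w_j\}.
\end{equation}
For $w_j=1$, this holds because $H_j$ is $2$-transitive on $E_j\setminus\{0\}$. For $w_j=Z_f$, the group $L_j$ has three orbits: $\{0\}$, the set $\{x\neq0:f\cdot x=0\}$, and the set $\{x:f\cdot x=1\}$. It is $2$-transitive on each of the last two. The complement of the invariant vectors is thus the sum of two irreducible representations of different dimensions, on which $Z_f$ equals $1$ and $-1$. The case $w_j=X_e$ follows by Fourier transform.

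Let $\mathcal A$ be the algebra spanned by the orthonormal elements $w_{F'}=\prod_{j\in F'}w_j$, for $F'\subset F$. The contraction $y=\Phi(w)$ is fixed by $\prod_jL_j$. Take $n\geq\max F$, and put $q=\prod_{j\leq n}(1-p_j)$. By (\ref{eq:commutant}), there is a contraction $y'\in\mathcal A$ with $E_{N_{\leq n}}(y)q=y'q$. By (\ref{eq:sizes}), $\tau(1-q)\leq3\cdot10^{-9}$. Letting $n\to\infty$, we get
\[
\dist(y,\mathcal A)\leq2\sqrt{3\cdot10^{-9}}.
\]

Now let $j\in F$. The $w_{F'}$ with $j\notin F'$ are fixed by $H_j$. The average of $w$ over $H_j$ is the mean of $D_j-1$ orthonormal elements, and $\Phi$ is a contraction of $L^2(N)$ that commutes with $H_j$. Hence
\[
\sum_{F'\not\ni j}\vert\tau(yw_{F'}^*)\vert^2\leq\Big\Vert\int_{H_j}h(y)\,dh\Big\Vert_2^2\leq\frac1{D_j-1}.
\]
Summing over $j\in F$ gives $\Vert E_{\mathcal A}(y)-\lambda(w)w\Vert_2^2\leq10^{-9}$. This proves (\ref{eq:eigen}).

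For a pure $w\in N_{>b}$, (\ref{eq:close}) and (\ref{eq:eigen}) give $\Vert E_B(w)-\lambda(w)w\Vert_2\leq\eta/2$. Apply $1-E_B$ if $\lambda(w)\geq1/2$, and $E_B$ if $\lambda(w)<1/2$. We find that
\begin{itemize}
\item in the first case $\dist(w,B)\leq\eta$, and we say that $w$ is \textbf{inside};
\item in the second case $\Vert E_B(w)\Vert_2\leq\eta$, and we say that $w$ is \textbf{outside}.
\end{itemize}
The function $\lambda$ is $K$-invariant. So for $j>b$ and $i\in\{0,1\}$, the non-trivial elements of $W_j^i$ are all inside or all outside.

\medskip
Step 3. \emph{For all large $j$, one of $W_j^0$, $W_j^1$ is inside.} Fix $l$ such that every unitary of $Q_{>l}$ is within $\eta$ of $N_{>b}$. Let $j>b$ be so large that $\Vert ucu^*-c\Vert_2\leq\eta$ for all $u\in\UU(N_j)$ and $c\in\UU(Q_{\leq l})$. Suppose that $W_j^0$ and $W_j^1$ are both outside.

Let $e$ and $f$ be the first and second basis vectors of $E_j$. The transvection $x\mapsto x+(f\cdot x)e$ belongs to $H_j$, and its unitary is
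\[
U=\tfrac12(1+Z_f+X_e-X_eZ_f).
\]
Thus $U=U^*$ and $\tau(U)=1/2$. We estimate $z=E_B(U)$ in two ways.

\emph{Upper bound.} Put $v=X_eZ_f$. Let $v'$ be its image under the element of $H_j$ that permutes cyclically the first three basis vectors. Then $v$ and $v'$ anticommute. As $B$ is abelian, (\ref{eq:equivariant}) gives
\[
2=\Vert vv'-v'v\Vert_2\leq2\,\dist(v,B)+2\,\dist(v',B)\leq4\,\dist(v,B)+2\eta.
\]
Hence $\Vert E_B(v)\Vert_2^2\leq0.751$. Since $\tau(v)=0$, and since $Z_f$ and $X_e$ are outside,
\begin{equation}\label{eq:upper}
\tau(z^2)\leq\tfrac14\big(\sqrt{1.751}+2\eta\big)^2<0.44.
\end{equation}

\emph{Lower bound.} The products $c=c_1c_2$, with $c_1\in\UU(B\cap Q_{\leq l})$ and $c_2\in\UU(B\cap Q_{>l})$, form a group $\mathcal G$ that generates $B$. Apply (\ref{eq:equivariant}) to $E_{N_{>b}}(c_2)$, to get $\dist(Uc_2U,B)\leq3\eta$. It follows that $\dist(UcU,B)\leq4\eta$.

With $c'=E_B(UcU)$, this reads $\Vert Uc-c'U\Vert_2\leq4\eta$. Applying $E_B$ gives $\Vert zc-zc'\Vert_2\leq4\eta$. Therefore
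\[
\Vert(zU)c-c(zU)\Vert_2\leq\Vert z(Uc-c'U)\Vert_2+\Vert(zc'-zc)U\Vert_2\leq8\eta\qquad\text{for all }c\in\mathcal G.
\]
Since $B$ is maximal abelian, $E_B(zU)=z^2$ lies in the closed convex hull of the $c^*(zU)c$. Hence
\[
\tau(z^2(1-z^2))=\Vert zU-z^2\Vert_2^2\leq(8\eta)^2.
\]
As $z$ is a self-adjoint contraction, we conclude that
\[
\tfrac12-\tau(z^2)=\tau(z-z^2)\leq\tau(\vert z\vert(1-\vert z\vert))\leq\tau(z^2(1-z^2))^{1/2}\leq8\eta.
\]
This contradicts (\ref{eq:upper}).

\medskip
Step 4. \emph{Conclusion.} Choose $b'\geq b$ and $\eps$ such that $W_j^{\eps_j}$ is inside for all $j>b'$. All elements of the group $W=W_\eps\cap N_{>b'}$ are pure. A product of two inside elements of $W$ is within $2\eta$ of $B$. It cannot be outside, so it is inside. By induction, all of $W$ is inside, and (F1) gives $W''\prec B$. Since $C_\eps$ is the tensor product of $W''$ with a finite dimensional algebra, $C_\eps\prec B$. By (F2), $C_\eps\sim B$.
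\hfill$\square$

\bigskip
We can now prove Theorem~\ref{th:classification}. Put $P=N\ot\ZZ$, and denote the diagonal action on $P$ again by $\sigma$. The action on $Y$ is free and ergodic. So $\ZZ'\cap M=P$ and $P'\cap M=\ZZ$, and $M$ is a factor.

\medskip
Step 1. \emph{Solutions give distinct Cartan subalgebras.} The algebra $C_\eps\ot\ZZ$ is maximal abelian in $M$ and regular in $P$. If $\eps$ is a solution, it is also normalized by an element of $\UU(N)u_g$, for each $g$. So it is a Cartan subalgebra of $M$.

Let $\eps,\eps'$ be solutions, and suppose that $u\in\UU(M)$ conjugates $C_\eps\ot\ZZ$ onto $C_{\eps'}\ot\ZZ$. Write $u=\sum_gx_gu_g$, with $x_g\in P$. Then
\begin{equation}\label{eq:fourier}
x_g\,\sigma_g(a)=(uau^*)\,x_g
\end{equation}
for all $a\in C_\eps\ot\ZZ$. Some $x_g$ is non-zero. Evaluating at a typical point $y$ of its support, we see that $x_g(y)\sigma_g(C_\eps)$ lies in the closure of $C_{\eps'}x_g(y)$. Hence $\sigma_g(C_\eps)\prec C_{\eps'}$ in $N$. By (F2), $C_\eps\sim\sigma_g(C_\eps)\sim C_{\eps'}$, and Proposition-Definition~\ref{prop:infinity} gives $\eps=^*\eps'$.

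\medskip
Step 2. \emph{Every Cartan subalgebra $A\subset M$ has a unitary conjugate containing $\ZZ$.} By (F3), $A\prec P$. By (F1), $\ZZ\prec A$. So there are projections $p\in\ZZ$, $q\in A$, a normal unital homomorphism $\varphi:\ZZ p\to Aq$, and a non-zero partial isometry $v\in qMp$ with $\varphi(x)v=vx$.

The projection $vv^*$ belongs to $\varphi(\ZZ p)'\cap qMq$, in which $Aq$ is maximal abelian. By (F5), we may assume that $vv^*\in A$. The projection $f=v^*v$ commutes with $\ZZ$, so $f\in P$. The algebra $A_1=v^*Av$ is a Cartan subalgebra of $fMf$ and contains $\ZZ f$. In particular, it is maximal abelian in $fPf$.

Since $P$ is of type II$_1$, (F5) provides a projection $f_0\in A_1$ with central trace $E_\ZZ(f_0)=p_0/k$, where $p_0\in\ZZ$ is a projection of trace $1/l$, and $k,l$ are integers. Split $p_0$ into $k$ projections that are equivalent to $f_0$ in $P$. By ergodicity, $l$ partial isomorphisms of the orbit relation of $\Gamma\acts Y$ carry $p_0$ onto a partition of $1$. Composing, we get partial isometries $v_1,\dots,v_{kl}\in M$ with
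\[
v_i^*v_i=f_0,\qquad v_iv_i^*\in P,\qquad\sum_iv_iv_i^*=1,\qquad v_i^*\ZZ v_i\subset\ZZ f_0.
\]
Then $\bigoplus_iv_iA_1v_i^*$ is a Cartan subalgebra of $M$ containing $\ZZ$. One of its corners is conjugate to a corner of $A$, so it is unitarily conjugate to $A$ by (F2).

\medskip
Step 3. \emph{A field of Cartan subalgebras of $N$.} We may now assume that $\ZZ\subset A\subset P$. Then $A$ is a Cartan subalgebra of the intermediate algebra $P$ \cite{Dye63}. It disintegrates as $A=\int_Y^\oplus A_y\,d\nu(y)$, where $(A_y)$ is a measurable family of Cartan subalgebras of $N$.

Fix $g\in\Gamma$, and let $u$ run through a countable subgroup of the normalizer of $A$ that generates $M$. The coefficients $x_g=E_P(uu_g^*)$ span a dense subspace of $L^2(P)$. So for almost every $y$, one of them is non-zero at $gy$. They satisfy (\ref{eq:fourier}) for all $a\in A$. As in Step 1, this yields
\begin{equation}\label{eq:field}
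\sigma_g(A_y)\sim A_{gy}\qquad\text{for all }g\in\Gamma\text{ and almost all }y.
\end{equation}

Step 4. \emph{The field is constant up to conjugacy.} Let $\Lambda=\sigma^{-1}(G_0)$ act on $Y\times K$ by $g(y,k)=(gy,\sigma_gk)$. This action has spectral gap. Indeed, $\ker\sigma$ provides inequality (\ref{eq:gap}) on $(L^2(Y)\ominus\mathbb C)\otimes L^2(K)$, and $G_0$ provides it on $L^2(K)$.

The family $B_{y,k}=k^{-1}(A_y)$ is measurable. By (\ref{eq:field}), for $g\in\Lambda$,
\[
B_{gy,\sigma_gk}=k^{-1}\sigma_g^{-1}(A_{gy})\sim B_{y,k}.
\]
By Lemma~\ref{lem:gap}, there is a Cartan subalgebra $B\subset N$ such that $k^{-1}(A_y)\approx B$ for almost all $(y,k)$.

Fix $y$ such that this holds for almost all $k$. Given $k_0\in K$, choose $k$ such that it holds for both $k$ and $kk_0^{-1}$. Then
\[
k_0(B)\approx k_0k^{-1}(A_y)\approx B.
\]
So $k_0(B)\approx B$ for \emph{every} $k_0\in K$, and consequently $A_y\approx B$ for almost every $y$.

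Proposition~\ref{prop:invariant} therefore applies to almost every $A_y$, and gives $A_y\sim C_{\eps(y)}$. All these $C_{\eps(y)}$ are $\approx B$. By Proposition-Definition~\ref{prop:infinity}(c), we may take $\eps(y)=\eps$ independent of $y$. By (\ref{eq:field}), $\eps$ is a solution. A measurable choice of unitaries conjugating $A_y$ onto $C_\eps$ defines a unitary of $P$ that conjugates $A$ onto $C_\eps\ot\ZZ$.
\hfill$\square$

\begin{thebibliography}{MvN36}

\bibitem[CFW81]{CFW81} A.~Connes, J.~Feldman and B.~Weiss. An amenable equivalence relation is generated by a single transformation. {\em Ergodic Theory Dynam. Systems} 1 (1981).

\bibitem[CJ82]{CJ82} A.~Connes and V.~Jones. A II$_1$ factor with two nonconjugate Cartan subalgebras. {\em Bull. Amer. Math. Soc.} 6 (1982).

\bibitem[CT11]{CT11} Y.~Cornulier and R.~Tessera. A characterization of relative Kazhdan property T for semidirect products with abelian groups. {\em Ergodic Theory Dynam. Systems} 31 (2011).

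\bibitem[Dye63]{Dye63} H.~Dye. On groups of measure preserving transformations II. {\em Amer. J. Math.} 85 (1963).

\bibitem[EJ10]{EJ10} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. {\em Invent. Math.} 179 (2010).

\bibitem[FM77]{FM77} J.~Feldman and C.~C.~Moore. Ergodic equivalence relations, cohomology, and von Neumann algebras I, II. {\em Trans. Amer. Math. Soc.} 234 (1977).

\bibitem[Gab11]{Gab11} D.~Gaboriau. Free product actions with relative property (T) and trivial outer automorphism groups. {\em J. Funct. Anal.} 260 (2011).

\bibitem[Ioa11]{Ioa11} A.~Ioana. Cocycle superrigidity for profinite actions of property (T) groups. {\em Duke Math. J.} 157 (2011).

\bibitem[Ioa15]{Ioa15} A.~Ioana. Cartan subalgebras of amalgamated free product II$_1$ factors. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem[Kad84]{Kad84} R.~Kadison. Diagonalizing matrices. {\em Amer. J. Math.} 106 (1984).

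\bibitem[Kas07]{Kas07} M.~Kassabov. Universal lattices and unbounded rank expanders. {\em Invent. Math.} 170 (2007).

\bibitem[Kec95]{Kec95} A.~Kechris. {\em Classical descriptive set theory}. Springer, 1995.

\bibitem[KV17]{KV17} A.~S.~Krogager and S.~Vaes. A class of II$_1$ factors with exactly two group measure space decompositions. {\em J. Math. Pures Appl.} 108 (2017). arXiv:1512.06677.

\bibitem[KV19]{KV19} A.~S.~Krogager and S.~Vaes. Thin II$_1$ factors with no Cartan subalgebras. {\em Kyoto J. Math.} 59 (2019). arXiv:1611.02138.

\bibitem[MvN36]{MvN36} F.~Murray and J.~von Neumann. On rings of operators. {\em Ann. of Math.} 37 (1936).

\bibitem[OP10a]{OP10a} N.~Ozawa and S.~Popa. On a class of II$_1$ factors with at most one Cartan subalgebra. {\em Ann. of Math.} 172 (2010).

\bibitem[OP10b]{OP10b} N.~Ozawa and S.~Popa. On a class of II$_1$ factors with at most one Cartan subalgebra, II. {\em Amer. J. Math.} 132 (2010).

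\bibitem[Pop06a]{Pop06a} S.~Popa. On a class of type II$_1$ factors with Betti numbers invariants. {\em Ann. of Math.} 163 (2006).

\bibitem[Pop06b]{Pop06b} S.~Popa. Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. {\em Invent. Math.} 165 (2006).

\bibitem[Pop19]{Pop19} S.~Popa. Constructing MASAs with prescribed properties. {\em Kyoto J. Math.} 59 (2019).

\bibitem[PS70]{PS70} R.~Powers and E.~St\o rmer. Free states of the canonical anticommutation relations. {\em Comm. Math. Phys.} 16 (1970).

\bibitem[PV14]{PV14} S.~Popa and S.~Vaes. Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups. {\em Acta Math.} 212 (2014).

\bibitem[Spa18]{Spa18} P.~Spaas. Non-classification of Cartan subalgebras for a class of von Neumann algebras. {\em Adv. Math.} 332 (2018). arXiv:1710.10771.

\bibitem[SV12]{SV12} A.~Speelman and S.~Vaes. A class of II$_1$ factors with many non conjugate Cartan subalgebras. {\em Adv. Math.} 231 (2012).

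\bibitem[Vae08]{Vae08} S.~Vaes. Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

\bibitem[Voi96]{Voi96} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras. {\em Geom. Funct. Anal.} 6 (1996).

\end{thebibliography}

\end{document}
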